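\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\wa}{\mathsf a}
\newcommand{\wb}{\mathsf b}
\newcommand{\wc}{\mathsf c}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The conformal spectrum of the critical $ADE$ lattice models]{A proof of the conformal spectrum conjecture\\ for the critical $ADE$ lattice models}
\author{Claude}
\date{Autonomous unpublished manuscript}

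\begin{document}

\begin{abstract}
We prove that the torus partition function of the critical RSOS model of any simply laced Dynkin diagram with Coxeter number $h\ge3$ converges to the modular invariant of the corresponding unitary minimal model. The main step determines the whole low-lying spectrum of the six-vertex transfer matrix at anisotropy $-\cos(\pi/h)$, with multiplicities and with no hypothesis on Bethe roots or zeros of eigenvalues. The central charge comes from the level $2$ restricted $Q$-system of type $D$. Special cases are the partition function of the three-state Potts model and Pinson's formula for bond percolation on the square lattice.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
For $n\ge2$, the level $2$ restricted $Q$-system of type $D_n$ is
\[
(z^{(a)})^2=1+\prod_{b\sim a}z^{(b)},\qquad 1\le a\le n,
\]
where $D_2=A_1\times A_1$ and $D_3=A_3$. Its positive solution is $z^{(a)}=a+1$ for $a\le n-2$ and $z^{(n-1)}=z^{(n)}=\sqrt n$. This is the first case of the quantum dimension solution, which Lee \cite{Lee} established in type $D$ for every level. Let $L(x)=\operatorname{Li}_2(x)+\frac12\log x\log(1-x)$ be the Rogers dilogarithm.

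\begin{theorem}[\cite{Kir,Nak}]\label{dilog}
The positive solution satisfies
\[
\sum_{a=1}^n L\bigl(1-(z^{(a)})^{-2}\bigr)=(n-1)\frac{\pi^2}{6}.
\]
\end{theorem}

Restricted $Q$-systems and their dilogarithm identities were introduced in order to identify the conformal field theories of critical restricted solid-on-solid (RSOS) models \cite{BR,KP,KNS}. The dilogarithm identities are now theorems. The passage from the lattice model to the $Q$-system, however, has relied on the string hypothesis or on numerically observed patterns of zeros. Here we carry out this passage rigorously for the models of Andrews--Baxter--Forrester \cite{ABF} and Pasquier \cite{Pas1}.

\subsection{Notation}
Fix an integer $h\ge3$ and put $g=1-1/h$ and $\delta=\pi i/2$. We write $f^{[j]}(x)=f(x+j\delta)$ and $f^\pm=f^{[\pm1]}$. Let $\Sigma$ be the closed strip $|\Im x|\le\pi/2$, and let $[a]_v=v^{a-1}+v^{a-3}+\dots+v^{1-a}$. Define
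\[
\wa=-i\sinh\frac{x+\delta}{h},\qquad \wb=i\sinh\frac{x-\delta}{h},\qquad \wc=\sin\frac\pi h .
\]
These weights are positive for $x=iy$ with $|y|<\pi/2$. Put $K(x)=1/(2\pi\cosh x)$, so that $\int_\R K=1/2$. In the interior of $\Sigma$ put
\[
\beta(x)=\exp\int_\R K(x-y)\log\Bigl(\sinh^2\frac yh+\sin^2\frac\pi h\Bigr)dy .
\]
We work on the square lattice on a torus with $M$ rows of length $N$. Both $N$ and $M$ are always even.

\emph{The RSOS model.} Let $X$ be a simply laced Dynkin diagram with Coxeter number $h$, and let $\psi$ be the Perron--Frobenius vector of its adjacency matrix $\mathcal I(X)$. A configuration assigns a node of $X$ to each face, so that adjacent faces carry adjacent nodes. A vertex whose NE, NW, SW, SE faces carry $j_1,j_2,j_3,j_4$ has weight
\[
\wa\,\mathbf 1_{j_1=j_3}\Bigl(\frac{\psi_{j_2}\psi_{j_4}}{\psi_{j_1}\psi_{j_3}}\Bigr)^{1/4}
+\wb\,\mathbf 1_{j_2=j_4}\Bigl(\frac{\psi_{j_1}\psi_{j_3}}{\psi_{j_2}\psi_{j_4}}\Bigr)^{1/4}.
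\]
Let $Z_X(N,M;x)$ be the partition function divided by $\beta(x)^{NM}$.

\emph{The six-vertex model.} Orient the edges so that two arrows enter each vertex. A vertex has weight $\wa$ if all its arrows point up and right, or all point down and left. It has weight $\wb$ if all point up and left, or all point down and right. Otherwise it has weight $\wc$. Let $2m$ be the net upward flux through a row and $2m'$ the net rightward flux through a column. Let $Z_{m,m'}(N,M;x)$ be the total weight of the configurations with these fluxes, divided by $\beta(x)^{NM}$. A quarter turn gives
\begin{equation}\label{rot}
Z_{m,m'}(N,M;x)=Z_{m',-m}(M,N;-x).
\end{equation}
For $\alpha\in\R$, let $\mathbf T_\alpha(x)$ be the row transfer matrix in which one horizontal edge has the extra weight $e^{\pi i\alpha}$ if it points right and $e^{-\pi i\alpha}$ if it points left. It preserves the subspace of flux $2m$, which we call the sector $m$.

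Finally, $\eta$ is the Dedekind function, and $\chi_{i,j}$ ($1\le i\le h-2$, $1\le j\le h-1$) are the characters of the Virasoro minimal model of central charge $1-6/(h(h-1))$. We denote by $(\mathcal N^X_{jk})$ the $\widehat{\mathfrak{sl}}_2$ modular invariant of level $h-2$ and type $X$ \cite{CIZ}. In type $A$ it is the identity matrix.

\subsection{Statement of the conjecture and the main theorem}
By the scaling limit we mean $N,M\to\infty$ with $M/N\to\rho\in(0,\infty)$. For $x=iy$ with $|y|<\pi/2$ put $\tau=i\rho e^{iy}$. Every point of the upper half-plane arises in this way.

\begin{conjecture}[\cite{Hu,Car,Pas2,DSZ}]\label{conj}
In the scaling limit,
\[
Z_X(N,M;iy)\longrightarrow\sum_{i=1}^{h-2}\sum_{j,k=1}^{h-1}\mathcal N^X_{jk}\,\chi_{i,j}(\tau)\overline{\chi_{i,k}(\tau)} .
\]
\end{conjecture}

The right side is twice the partition function of the minimal model $(A_{h-2},X)$. The factor $2$ counts the two ways of placing the bipartite graph $X$ on the lattice.

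The case $A_2$ is trivial, and $A_3$ is the Ising model, which Ferdinand and Fisher \cite{FF} treated by free fermions. Kl\"umper and Pearce \cite{KP} derived the conformal weights in type $A$ under analyticity assumptions. Morin-Duchesne, Kl\"umper and Pearce \cite{MKP} treated percolation under similar assumptions. Among the rigorous results on the six-vertex model, the bulk free energy is established in \cite{DKKMT}. Kozlowski \cite{Koz} obtains conformal asymptotics for families of Bethe states with real roots, and \cite{DKLM} proves convergence of the height function in the plane to the Gaussian free field. Conjecture \ref{conj} requires control of \emph{all} eigenvalues, and we know of no earlier proof for $h\ge5$.

\begin{mainthm}
Let $h\ge3$.
\begin{enumerate}
\item Fix $m\in\Z$ and $\alpha\in\R$. To an integer $e$ and partitions $\mu_+,\mu_-$ attach
\[
E_\pm=\frac{(\alpha+e\mp gm)^2}{4g}+|\mu_\pm|-\frac1{24}.
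\]
Let $E\in\R$ be different from all the numbers $E_++E_-$. For large $N$, consider the eigenvalues of $\beta(x)^{-N}\mathbf T_\alpha(x)$ in the sector $m$ whose modulus at $x=0$ is at least $e^{-2\pi E/N}$. Counted with multiplicity, they are in bijection with the triples $(e,\mu_+,\mu_-)$ for which $E_++E_-<E$. Locally uniformly in $\Sigma$, they equal
\[
\pm\exp\Bigl(-\frac{2\pi}N\bigl(E_+e^x+E_-e^{-x}+o(1)\bigr)\Bigr).
\]
\item In the scaling limit,
\[
Z_{m,m'}(N,M;iy)\longrightarrow\mathcal Z_{m,m'}(\tau)=\sqrt{\frac g{\Im\tau}}\,\frac{e^{-\pi g|m'+m\tau|^2/\Im\tau}}{|\eta(\tau)|^2}.
\]
\item Conjecture \ref{conj} holds for every $X$ with Coxeter number $h$.
\end{enumerate}
\end{mainthm}

The three parts are proved in Theorems \ref{main1} and \ref{main2}. We never classify the zeros of the eigenvalues. A maximum principle shows that a low-lying eigenvalue approaches a constant solution of the $T$-system, that is, a solution of a twisted $Q$-system of type $D$. A dilogarithm computation then fixes its energies modulo $\frac14\Z$. The multiplicities follow from analyticity in $\alpha$ and the symmetry \eqref{rot}.

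The dilogarithm computation is a version of the one in \cite{KP}, arranged in the spirit of \cite{FS}. The use of \eqref{rot} goes back to Cardy \cite{Car}, and our bound on the number of states adapts an argument of Hartman, Keller and Stoica \cite{HKS}.

Section \ref{review} recalls the $T$-system. Section \ref{prelim} analyzes individual eigenvalues, and Section \ref{proof} counts them.

\section{Review on the $T$-system}\label{review}

References for this section are \cite{Bax,KNS,KSS}. For the moment, give the $j$-th column the parameter $x-\xi_j$, and put $\phi(x)=\prod_{j=1}^N\sinh\frac{x-\xi_j}h$. The matrices $\mathbf T_\alpha(x)$, $x\in\C$, commute. An eigenvalue always means a joint eigenvalue, regarded as a function of $x$. Reflecting a row and reversing all arrows shows that the adjoint of $\mathbf T_\alpha(x)$ is obtained by conjugating $x$ and the $\xi_j$.

\begin{theorem}\label{TQ}
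Let $(-1)^mT$ be an eigenvalue in the sector $m$, and put $n=N/2-m$ and $\omega=e^{\pi i\alpha}$. There is a nonzero linear combination $Q$ of the functions $e^{jx/h}$, $j=-n,-n+2,\dots,n$, such that
\[
TQ=\omega\,\phi^+Q^{[-2]}+\omega^{-1}\phi^-Q^{[2]}.
\]
Define $T_a$ by $T_0=\phi$, $T_1=T$ and $T_aT^{[a+1]}=\phi^{[a]}T_{a+1}^++\phi^{[a+2]}T_{a-1}^-$. Then the $T_a$ are Laurent polynomials in $e^{x/h}$, and
\begin{gather*}
T_a^+T_a^-=\phi^{[a+1]}\phi^{[-a-1]}+T_{a-1}T_{a+1},\\
T_h=T_{h-2}+(-1)^n(\omega^h+\omega^{-h})\phi^{[h]},\qquad
\lim_{x\to\pm\infty}T_a/\phi=[a+1]_{\omega e^{\pm\pi im/h}} .
\end{gather*}
\end{theorem}

We recall why this holds for every eigenvalue. For generic $\xi_j$ and large complex $\omega$, the Bethe equations have a solution near each $n$-element subset of $\{\xi_j-\delta\}$. The resulting Bethe vectors form an eigenbasis. For these eigenvalues
\[
T_a=Q^{[a+1]}Q^{[-a-1]}\sum_{j=-a,-a+2,\dots,a}\frac{\omega^j\phi^{[j]}}{Q^{[j+1]}Q^{[j-1]}},
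\]
and the assertions follow from the Bethe equations and $Q^{[2h]}=(-1)^nQ$. The assertions are Zariski closed conditions, and every component of the variety of eigenvalues dominates the parameter space. So they hold for all parameters.

From now on $\xi_j=0$, except in the proof of Lemma \ref{ground}. Then $\mathbf T_\alpha(x)$ is Hermitian for real $x$. By Rellich's theorem its eigenvalues form \emph{branches} which are real analytic in $\alpha$. For irrational $\alpha$ no $T_a$ vanishes identically, so the quadratic relation shows that all $T_a$ are real on $\R$. By continuity this holds for all $\alpha$.

For $0\le a\le h$ let $B_a=\exp(K*\log|\phi^{[a+1]}|^2)$, so that $B_1=\beta^N$. The Poisson--Jensen formula for a strip gives
\begin{gather*}
B_a^+B_a^-=B_{a-1}B_{a+1}=\phi^{[a+1]}\phi^{[-a-1]}\qquad(1\le a\le h-1),\\
B_h=B_{h-2}=\cosh^N(x/h),\qquad \phi=B_0\tanh^N(x/2).
\end{gather*}
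The $B_a$ extend meromorphically to $\C$, with zeros and poles only on $i\R$. For $a\ge1$ there are none in $|\Im x|<3\pi/2$. Moreover $B_a/\phi\to1$ at both ends of any horizontal strip.

Put $t_a=T_a/B_a$, $t_{-1}=0$, $s=h\alpha+m$ and $\kappa=e^{\pi is}$. We also call the family $t=(t_a)$ an eigenvalue. It satisfies
\begin{equation}\label{Tsys}
\begin{gathered}
t_a^+t_a^-=1+t_{a-1}t_{a+1}\qquad(0\le a\le h-1),\\
t_0=\tanh^N(x/2),\qquad t_h=t_{h-2}+\kappa+\kappa^{-1},
\end{gathered}
\end{equation}
and $t_a(+\infty)=[a+1]_{e^{\pi is/h}}$. For $a=h-1$ the right side factors as $(1+\kappa t_{h-2})(1+\kappa^{-1}t_{h-2})$. If we replace $t_0$ and $\kappa$ by $1$, the positive solution of type $D_h$ gives the constant solution $t_a=a+1$, where $t_{h-1}=z^{(h-1)}z^{(h)}$.

By definition,
\begin{equation}\label{trace}
\sum_{m'}Z_{m,m'}(N,M;x)e^{2\pi i\alpha m'}=\sum_{t\text{ in the sector }m}t_1(x)^M .
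\end{equation}
At $x=\delta$ the matrix $\wc^{-N}\mathbf T_\alpha$ is the twisted cyclic shift, and $B_1(\delta)=\pm\wc^N$. Hence
\begin{equation}\label{mom}
t_1(\delta)^N=e^{2\pi i\alpha m}.
\end{equation}

\begin{lemma}\label{linear}
Let $U=t_1/t_0^-$. For $1\le a\le h-1$,
\begin{align}
U^{[a+1]}t_a&=t_{a+1}^++t_{a-1}^-,\label{rec}\\
U^{[a+1]}&=t_a^{[2]}t_{a-1}^--t_{a+1}^+t_{a-2}.\label{poly}
\end{align}
The function $U$ is holomorphic on $\pi\le\Im x\le(h-1)\pi$ and real on $\Im x=h\pi/2$.
\end{lemma}

\begin{proof}
By continuity we may take $\alpha$ irrational. From \eqref{Tsys} we get
\[
t_{a-1}^+(t_{a+1}^++t_{a-1}^-)=t_a(t_a^{[2]}+t_{a-2}).
\]
Since \eqref{rec} holds for $a=0$, it follows for all $a$ by induction. Multiplying $t_at_a^{[2]}-t_{a-1}^+t_{a+1}^+=1$ by $U^{[a+1]}$ and using \eqref{rec} twice gives \eqref{poly}. For $2\le a\le h-1$, formula \eqref{poly} shows that $U$ is holomorphic on $a\pi/2\le\Im x\le(a+1)\pi/2$. Finally,
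\[
U^{[h]}t_{h-1}=t_{h-2}^++t_{h-2}^-+\kappa+\kappa^{-1}
\]
is real on $\R$, and we conclude by reflection.
\end{proof}

\section{Preliminary computations}\label{prelim}

The letters $c,C$ denote positive constants independent of $N$.

\subsection{The ground state}
The \emph{ground state} $t^\circ$ is the Perron--Frobenius eigenvalue for $\alpha=0$ and $m=0$.

\begin{lemma}\label{ground}
For $1\le a\le h$, the function $t_a^\circ$ has no zero in $\Sigma$ and is positive on $\R$.
\end{lemma}

\begin{proof}
We deform the model as in the quantum transfer matrix method \cite{KSS}, taking $\xi_j=(-1)^ji\theta$ with $0\le\theta\le\pi/2$. For $\theta<\pi/2$ the weights at $x=0$ are positive, and $\mathbf T_0(0)$ is a primitive nonnegative matrix in the sector $0$. For $\theta=\pi/2$ every arrow turns at every vertex, and $\mathbf T_0(0)$ has rank one and trace $2\wc^N$. So the leading eigenvalue is simple for all $\theta$, and it defines a continuous family $T$. Conjugating the $\xi_j$ only shifts them cyclically, so simplicity gives $\overline{T(\bar x)}=T(x)$. Hence all $T_a$ are real on $\R$.

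At $\theta=\pi/2$ both $\phi^\pm$ vanish to order $N/2$ at $0$, while $T(0)\ne0$. Hence $Q$ is a multiple of $\sinh^{N/2}(x/h)$, and
\[
T_a=(a+1)\Bigl(\sinh\frac{x+(a+1)\delta}h\sinh\frac{x-(a+1)\delta}h\Bigr)^{N/2}.
\]
For $1\le a\le h-1$ this has no zero in $\Sigma$.

The set of $\theta$ for which $T_1,\dots,T_{h-1}$ have no zero in $\Sigma$ is open, since $T_a/\phi\to a+1$ at both ends of $\Sigma$. At a limit point of this set, Hurwitz's theorem excludes interior zeros, so $T_0,\dots,T_h\ge0$ on $\R$. Then $|T_a^\pm|^2\ge|\phi^{[a+1]}|^2>0$ on $\R$, which excludes boundary zeros. The set is therefore closed and contains $\theta=0$. For $a=h$ we use $t_h^\circ=t^\circ_{h-2}+2$, which is positive on $\R$. The function $\log t_{h-2}^\circ$ is defined on $\Sigma$, and only this positivity and the cases $a\le h-1$ are used below.\footnote{Accordingly, the assertion about zeros in $\Sigma$ is claimed only for $a\le h-1$.}
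\end{proof}

\begin{proposition}\label{dom}
For every eigenvalue $t$, with any $m$ and $\alpha$, we have on $\Sigma$
\[
|t_a|\le|t_a^\circ|,\qquad 1\le|t_a^\circ|\le a+1\qquad(1\le a\le h-1).
\]
\end{proposition}

\begin{proof}
Given nonnegative functions $u_1,\dots,u_{h-1}$ on $\R$, put $u_0=t_0$. Let $F_a(u)=1+u_{a-1}u_{a+1}$ for $a\le h-2$, and $F_{h-1}(u)=(1+u_{h-2})^2$. By \eqref{Tsys} and the Poisson--Jensen formula, $u=|t|$ satisfies
\begin{equation}\label{TBA}
\log u_a\le K*\log F_a(u).
\end{equation}
Equality holds for $t^\circ$ by Lemma \ref{ground}, so $t_a^\circ\ge1$. The constants $u_a=a+1$ satisfy the reverse inequality.

We compare solutions as in the uniqueness proofs for such integral equations \cite{HR}. Suppose that $u$ satisfies \eqref{TBA}, that $u'$ satisfies its reverse, and that the numbers $\nu_a=\sup\log^+(u_a/u_a')$ are finite. Then
\[
\nu_0=0,\qquad 2\nu_a\le\nu_{a-1}+\nu_{a+1}\quad(1\le a\le h-2),\qquad \nu_{h-1}\le\nu_{h-2}.
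\]
This forces all $\nu_a=0$, which proves the claims on $\R$. They follow on $\partial\Sigma$ from $|t_a^\pm|^2=|1+t_{a-1}t_{a+1}|$, and on $\Sigma$ from the maximum principle.
\end{proof}

\subsection{Low-lying eigenvalues}
By Proposition \ref{dom}, $H=\log|t_1^\circ/t_1|$ is nonnegative and superharmonic on $\Sigma$. We define the \emph{energy} of $t$ by
\[
\E(t)=N\int_{-1/2}^{1/2}H(x)\,dx .
\]
The function $H$ is the Poisson integral of its boundary values plus $\sum_\theta G(\cdot,\theta)$. Here $\theta$ runs over the zeros of $t_1$ in $\Sigma$, and $G$ is the Green function. For real $x$,
\begin{equation}\label{green}
G(x,\theta)=\operatorname{artanh}\frac{\cos\Im\theta}{\cosh(x-\Re\theta)},\qquad |t_0(\theta)|=e^{-NG(0,\theta)}.
\end{equation}
Comparing kernels, we obtain for each segment $J$ and compact set $\Omega$ in the interior of $\Sigma$
\begin{equation}\label{harnack}
H(x)\ge c\int_JH\qquad(x\in\Omega).
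\end{equation}
In particular $NH\ge c\,\E(t)$ on $\Omega$.

On $\R$ we have $t_0(y)\le C\min(1,e^{2|y|}/N^2)$. The Poisson integral of this bound is $O(e^{|\Re x|}/N)$. Since $|t_1^{\circ\pm}|^2\le1+3t_0$ on $\R$, it follows that
\begin{equation}\label{top}
0\le\log|t_1^\circ(x)|\le Ce^{|\Re x|}/N\qquad(x\in\Sigma).
\end{equation}

A \emph{low sequence} is a sequence of eigenvalues with $N\to\infty$ and bounded energy. We allow $m$ and $\alpha$ to depend on $N$. The next three lemmas concern a low sequence, so their estimates are uniform over all eigenvalues of bounded energy.

\begin{lemma}\label{expand}
There is $R=\log N-O(1)$ such that
\[
\bigl|\log|t_1(x)|\bigr|\le Ce^{|\Re x|}/N\qquad(x\in\Sigma,\ |\Re x|\le R).
\]
There are a sign $\epsilon$ and bounded real numbers $E_\pm$ such that
\begin{equation}\label{Epm}
N\log(\epsilon t_1(x))=-2\pi(E_+e^x+E_-e^{-x})+o(1)
\end{equation}
locally uniformly in $|\Im x|<\pi$. Moreover $E_+-E_-+\alpha m\in\Z+o(1)$.
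\end{lemma}

\begin{proof}
Let $\theta\in\Sigma$ be a zero of $t_1$, say with $\Im\theta\ge0$. The energy bound and \eqref{green} give
\[
N\cos\Im\theta\le C\cosh\Re\theta .
\]
By \eqref{Tsys} we have $(t_0t_2)(\theta-\delta)=-1$, so $|t_0(\theta-\delta)|\ge1/3$. By \eqref{green} again,
\[
N\sin\Im\theta\le\log3\cdot\cosh\Re\theta .
\]
Thus $|\Re\theta|\ge R+1$ for some $R=\log N-O(1)$. We also arrange that $3t_0\le1/2$ on $[-R-1,R+1]$.

Let $x\in\Sigma$ with $|\Re x|\le R$. The zeros, and the boundary points with $|\Re y|\ge R+1$, contribute at most $Ce^{|\Re x|}\E(t)/N$ to $H(x)$. The remaining boundary values of $H$ are $O(t_0(\Re y))$, and they contribute $O(e^{|\Re x|}/N)$. With \eqref{top} this proves the first claim.

Locally uniformly in the interior of $\Sigma$ we have $t_1^+t_1^-=1+O(e^{-cN})$. So the harmonic functions $N\log|t_1|$ are locally bounded in $|\Im x|<\pi$. Any limit $u$ satisfies $u^++u^-=0$ and therefore extends to $\C$. It is even in $\Im x$ and is $O(e^{|\Re x|})$. Its Fourier expansion in $\Im x$ shows that it is a real combination of $\Re e^{x}$ and $\Re e^{-x}$. We define $E_\pm$ by requiring \eqref{Epm} to be exact to first order at $x=0$, and \eqref{Epm} follows. The last claim is \eqref{mom}.
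\end{proof}

\begin{lemma}\label{wide}
The functions $t_1,\dots,t_h$ are uniformly bounded on $|\Im x|\le\pi$. The functions $U$ are uniformly bounded on $\pi\le\Im x\le(h-1)\pi$.
\end{lemma}

\begin{proof}
Let $S=\sup_\R|t_1^{[2]}|$, which is finite for each $N$. Since $|t_0^+|=1$ on $\R$, Lemma \ref{linear} and the maximum principle give $|U|\le S$ on $\pi\le\Im x\le(h-1)\pi$. By \eqref{rec} we have $t_a^{[2]}=U^{[a+1]}t_{a-1}^+-t_{a-2}$ for $2\le a\le h-1$. Hence
\[
|t_a|\le C(1+S)\qquad(|\Im x|\le\pi,\ 1\le a\le h).
\]
It remains to bound $S$. Consider
\[
f=t_1^{[2]}t_1^{[-2]}=\frac{(1+t_0t_2)^+\,(1+t_0t_2)^-}{t_1^2}.
\]
On $\R$ we have $f=|t_1^{[2]}|^2$, and $f\le C$ on $[-R,R]$ by Lemma \ref{expand}.

We next bound $f$ on the boundary of the half-strip $\Sigma\cap\{\Re x\ge R\}$. Note that $|t_0|\le C$ whenever $\Re x\ge R$. On the vertical side $|t_1|\ge c$, and one of the points $x\pm\delta$ lies in $\Sigma$. So $|f|\le C(1+S)$ there. On the horizontal sides, for real $y\ge R$,
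\[
|f(y\pm\delta)|=|t_1(y+3\delta)t_1(y+\delta)|=|(1+t_0t_2)(y+2\delta)|\le C(1+S).
\]
The left half-strip is treated in the same way. The maximum principle gives $S^2\le C(1+S)$.
\end{proof}

\begin{lemma}\label{plateau}
Let $x_N\in\R$. The following limits hold along a subsequence, locally uniformly in $|\Im x|<\pi$, for $1\le a\le h$.
\begin{enumerate}
\item If $\log N-|x_N|\to\infty$, then $t_a(x_N+x)\to\epsilon[a]_v$, where $\epsilon v^{h-1}=\lim\kappa$.
\item If $|x_N|-\log N\to\infty$, then $t_a(x_N+x)\to[a+1]_v$, where $v^h=\lim\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{wide} we can pass to limits of the translates, which we denote by the same letters.

(1) Here $t_0=0$ in the interior of $\Sigma$, and $t_1=\epsilon$ by Lemma \ref{expand}. Formula \eqref{poly} with $a=2$ gives $\epsilon t_2=U^+$ on $\pi/2<\Im x<\pi$. Thus $t_2$ extends to a bounded holomorphic function on $0\le\Im x\le(h-1)\pi/2$ which is real on both boundary lines. By reflection and Liouville's theorem it is a constant $\epsilon(v+v^{-1})$, and $U=v+v^{-1}$. Now \eqref{rec} gives $t_a=\epsilon[a]_v$. The last equation of \eqref{Tsys} becomes $\epsilon(v^{h-1}+v^{1-h})=\kappa+\kappa^{-1}$. Replace $v$ by $v^{-1}$ if necessary.

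(2) Here $t_0=1$. So $U=t_1$ is bounded on $0\le\Im x\le h\pi/2$ and real on both boundary lines. We conclude in the same way.
\end{proof}

\subsection{Lower bounds for the energy}

\begin{proposition}\label{gap}
Let $\alpha=0$ and let $N$ be large. Every eigenvalue in the sectors $0$ and $1$, other than the simple eigenvalue $t^\circ$, has energy at least $c$.
\end{proposition}

\begin{proof}
Suppose that $\E(t)\to0$ along a sequence. We show that $t_1=\pm t_1^\circ$ for large $N$. In the sector $0$ this contradicts the Perron--Frobenius theorem. In the sector $1$ it contradicts $t_1(+\infty)=2\cos(\pi/h)$.

The boundary values of $H$ give
\[
N\int_\R e^{-|y|}\log\frac{1+t_0t_2^\circ}{|1+t_0t_2|}\,dy\to0 .
\]
Take limits of $t$ and $t^\circ$ translated by $\log N$ or by $-\log N$. The limit of $t_0$ is positive on $\R$, and $|t_a|\le t_a^\circ$ on $\R$ for $1\le a\le h$. Hence $t_2=t_2^\circ$ in the limit. If $t_a=\pm t_a^\circ$, then \eqref{Tsys} gives $t_{a-1}t_{a+1}=t_{a-1}^\circ t_{a+1}^\circ$. So both neighbours also agree with the ground state, up to a common sign. Thus in the limit $t_a=\pm t_a^\circ$ for all $a$, and all products $t_{a-1}t_{a+1}$ are positive.

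Now fix a large $Y$. The real $x$ with $\bigl||x|-\log N\bigr|\ge Y$ form three intervals. By Lemma \ref{plateau}, on each segment $[x-\delta,x+\delta]$ over these intervals, $(t_1,\dots,t_h)$ is close to one of finitely many constant vectors. By continuity this vector is the same throughout an interval. The same holds for $t^\circ$, and at the endpoints the two vectors agree up to signs. Hence $|t_a|\ge1/2$ on $\Sigma$ for $1\le a\le h-1$ and large $N$.

These $t_a$ therefore have constant signs on $\R$. The limit above shows that $t_{a-1}t_{a+1}\ge0$ for $a\le h-2$, and that $\kappa=\pm1$ has the sign of $t_{h-2}$. So $|t|$ satisfies \eqref{TBA} with equality. The comparison in the proof of Proposition \ref{dom} gives $|t_1|=t_1^\circ$.
\end{proof}

We shall use the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec \cite{KL}, \cite{HaKS}. If nonnegative functions on $\Z^n$ satisfy
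\[
f_1(u)f_2(u')\le f_3\Bigl(\Bigl\lfloor\frac{u+u'}2\Bigr\rfloor\Bigr)f_4\Bigl(\Bigl\lceil\frac{u+u'}2\Bigr\rceil\Bigr)
\]
for all $u,u'$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

\begin{proposition}\label{sectors}
For large $N$ and any $\alpha$, every eigenvalue in the sector $m$ has energy at least $c|m|$.
\end{proposition}

\begin{proof}
Let $x=iy$ with $|y|\le1$. Let $\Theta_m=\Theta_{-m}$ be the Perron--Frobenius eigenvalue of $\mathbf T_0(x)$ in the sector $m$. It is the growth rate of the partition function of a long cylinder with free ends.

Describe a configuration by its height function, which changes by $\pm1$ across each edge and vanishes on a fixed even face. Write it as $2u$ on even faces and $2u+1$ on odd faces. Then $u$ is integer valued and gains $m$ around the cylinder. The constraint is $u_{\rm even}-u_{\rm odd}\in\{0,1\}$ for adjacent faces, and a vertex has weight
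\[
\wc\,(\wa/\wc)^{|u_{NW}-u_{SE}|}(\wb/\wc)^{|u_{NE}-u_{SW}|}.
\]
Since $\wa,\wb\le\wc$, the total weight is a product of log-concave functions of differences of $u$.

Let $u$ and $u'$ gain $m-1$ and $m+1$. The floor and the ceiling of $(u+u')/2$ both gain $m$. Passing to them replaces each pair of differences by a closest pair of integers with the same sum. So the product of the two weights does not decrease, and the inequality above gives $\Theta_{m-1}\Theta_{m+1}\le\Theta_m^2$.

By Proposition \ref{gap} and \eqref{harnack}, it follows that $\Theta_m/\Theta_0\le(\Theta_1/\Theta_0)^{|m|}\le e^{-c|m|/N}$. Every eigenvalue of $\mathbf T_\alpha(iy)$ in the sector $m$ has modulus at most $\Theta_m$, so $NH(iy)\ge c|m|$. Now apply \eqref{harnack} with $J=[-i,i]$.
\end{proof}

\subsection{The dilogarithm computation}
For $\lambda,\Lambda\in\C$ with $e^\Lambda=1+e^\lambda$, put
\[
\LL(\lambda,\Lambda)=-\operatorname{Li}_2(-e^\lambda)+\lambda\bigl(\Lambda-\operatorname{Log}(1+e^\lambda)\bigr).
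\]
Its jump across the cut lies in $2\pi^2\Z$. Modulo $2\pi^2\Z$ it is holomorphic, and
\begin{equation}\label{Lrules}
d\LL=\Lambda\,d\lambda,\quad \LL(\lambda+2\pi i,\Lambda)\equiv\LL(\lambda,\Lambda),\quad \LL(\lambda,\Lambda+2\pi i)\equiv\LL(\lambda,\Lambda)+2\pi i\lambda .
\end{equation}

Let $t$ be an eigenvalue with $t_a(+\infty)\ne0$ for $a\le h-1$. We work in a small neighbourhood of $\{\Re x\ge1,\ 0\le\Im x\le\pi/2\}$. Call $\theta$ \emph{bad} if $t_a(\theta)t_a(\theta-\delta)=0$ for some $a\le h-1$. There are finitely many bad points.

Let $\Gamma$ be a path from a point $\xi$ to $\xi+\delta$ which avoids them. Choose continuous logarithms $\ell_a$ of $t_a$ along $\Gamma-\delta$ followed by $\Gamma$. We always take $\ell_0=N\operatorname{Log}\tanh(x/2)$. All indices below lie in $\{0,\dots,h-1\}$. Put
\[
\lambda_a=\sum_{|b-a|=1}\ell_b,\qquad \Lambda_a=\ell_a(\xi+\delta)+\ell_a(\xi-\delta).
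\]
Then $\Lambda_0=0$. Write $\Lambda_{h-1}=\Lambda_++\Lambda_-$ with $e^{\Lambda_\pm}=1+\kappa^{\pm1}t_{h-2}(\xi)$. Define
\begin{align*}
\Psi(\Gamma)={}&\sum_{|a-b|=1}\Bigl(\ell_a(\xi)\ell_b(\xi-\delta)+\int_\Gamma\ell_a(x)\,d\ell_b(x-\delta)\Bigr)\\
&-\sum_{a=1}^{h-2}\LL(\lambda_a(\xi),\Lambda_a)-\sum_\pm\LL(\lambda_{h-1}(\xi)\pm\pi is,\Lambda_\pm),
\end{align*}
where the first sum is over ordered pairs.

\begin{lemma}\label{invariant}
Modulo $2\pi^2(\Z+s\Z)$, the number $\Psi(\Gamma)$ is independent of $\Gamma$ and of all choices.
\end{lemma}

\begin{proof}
Adding $2\pi i$ to $\ell_a$ adds $4\pi i\lambda_a(\xi)$ to the first sum and $4\pi i$ to $\Lambda_a$. By \eqref{Lrules} the changes cancel. A different splitting of $\Lambda_{h-1}$ changes $\Psi$ by a multiple of $4\pi^2s$.

Deform $\Gamma$ without meeting bad points. The derivative of the first sum with respect to $\xi$ is
\[
\sum_{|a-b|=1}(\ell_a'\ell_b^-+\ell_a^+\ell_b')=\sum_a\Lambda_a\lambda_a' .
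\]
By \eqref{Lrules}, $\Psi$ stays constant.

Finally let $\Gamma$ cross a bad point $\theta$, keeping $\xi$ and all $\ell_a(\xi)$ fixed. Suppose that $t_a$ vanishes at one of the two points $\theta$, $\theta-\delta$, and let $\theta'$ be the other. By \eqref{Tsys},
\[
e^{\lambda_a(\theta')}=-1\quad\text{if }a\le h-2,\qquad e^{\lambda_a(\theta')}=-\kappa^{\pm1}\quad\text{if }a=h-1 .
\]
In particular each integrand has at most one singular factor, and we may treat the zeros separately. This zero changes $\Lambda_a$ by $2\pi ik$ for some $k\in\Z$. It changes the first sum by $2\pi ik(\lambda_a(\xi)-\lambda_a(\theta'))$. The change comes from a jump of $\ell_a$ if $t_a(\theta)=0$, and from a residue if $t_a(\theta-\delta)=0$. By \eqref{Lrules}, the net change of $\Psi$ is congruent to $-2\pi ik\lambda_a(\theta')\in2\pi^2(\Z+s\Z)$.
\end{proof}

The same expression $\Psi$ is defined for the constant solution
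\[
t_a=[a+1]_{e^{i\vartheta}}\quad(0\le a\le n-1),\qquad \pi s=n\vartheta,
\]
with $n\ge2$ in place of $h$ and with $\ell_0=0$. Let $\Psi_n(\vartheta)$ be its value, continued from real logarithms at $\vartheta=0$ along a complex path avoiding the zeros of the $t_a$.

\begin{lemma}\label{constant}
We have $\Psi_n(\vartheta)=-(n-1)\pi^2/6+n(n-1)\vartheta^2$.
\end{lemma}

\begin{proof}
The first sum is $\sum_a\ell_a\lambda_a$, and $\Lambda_a=2\ell_a$. Since $1+e^{\pm in\vartheta}t_{n-2}=e^{\pm i(n-1)\vartheta}t_{n-1}$, we have $\Lambda_\pm=\ell_{n-1}\pm i(n-1)\vartheta$. Hence
\[
d\Psi_n=-(\Lambda_+-\Lambda_-)\,in\,d\vartheta=2n(n-1)\vartheta\,d\vartheta .
\]
For real arguments, $\LL(\lambda,\Lambda)-\frac12\lambda\Lambda=L(1-e^{-\Lambda})$. So $-\Psi_n(0)$ is the sum in Theorem \ref{dilog}.
\end{proof}

\begin{lemma}\label{cut}
Take a low sequence with $x_N=0$ in Lemma \ref{plateau}(1), and suppose that $s$ converges. Assume that $\epsilon=1$ and $v=e^{\pi ir/(h-1)}$ with $r\in\lim s+2\Z$. Assume also that $[a]_v\ne0$ for $1\le a\le h-1$. Then, for a suitable choice of branches,
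\[
\Psi([1,1+\delta])=4\pi^2E_++\Psi_{h-1}\Bigl(\frac{\pi r}{h-1}\Bigr)+o(1).
\]
\end{lemma}

\begin{proof}
Take $\ell_1=\operatorname{Log}t_1$. Then $\LL(\lambda_1,\Lambda_1)=-\operatorname{Li}_2(-t_0t_2)\to0$. Choose the other branches near those which define $\Psi_{h-1}$. The terms not involving $\ell_0$ then tend to $\Psi_{h-1}(\pi r/(h-1))$.

There remain the terms $(a,b)=(0,1),(1,0)$ of the first sum. By \eqref{Epm} they equal $-2\pi P(1)+o(1)$. Here $P(\xi)$ is the same bilinear expression in $\log\tanh(x/2)$ and $E_+e^x+E_-e^{-x}$. Both functions satisfy $f^++f^-=0$, so $P$ is constant for $\xi>0$. Let $\xi\to\infty$, where $\log\tanh(x/2)=-2e^{-x}+O(e^{-3x})$. We find
\[
P=2iE_+(1+\delta)+2iE_+(\delta-1)=-2\pi E_+ .\qedhere
\]
\end{proof}

\begin{corollary}\label{central}
For the ground state, $E_\pm\to-1/24$.
\end{corollary}

\begin{proof}
Since $t_a^\circ\ge1$ on $\R$, Lemma \ref{plateau}(1) forces $\epsilon=v=1$. No segment $[\xi,\xi+\delta]$ with $\xi\ge1$ meets a bad point. With logarithms that are real on $\R$ and $\Lambda_+=\Lambda_-$, the number $\Psi$ is therefore exactly constant in $\xi$. Hence $4\pi^2E_++\Psi_{h-1}(0)=\Psi_h(0)+o(1)$, and Lemma \ref{constant} applies. Finally $E_-=E_+$, because $t_1^\circ$ is real on the imaginary axis.
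\end{proof}

Put $\Delta_\pm(y)=(y\mp gm)^2/(4g)$, and fix a nondegenerate compact interval $I\subset(0,h^{-2})$.

\begin{proposition}\label{flow}
Fix $m$ and $\E_0>0$. There is a finite set of labels $(e,n_+,n_-)$, with
\[
e\in\Z,\qquad n_\pm\in\tfrac14\Z,\qquad n_+-n_-\in\Z,
\]
having the following property. For large $N$, each branch in the sector $m$ whose energy is at most $\E_0$ somewhere on $I$ has a unique label such that, uniformly on $I$,
\begin{equation}\label{parabola}
E_\pm(\alpha)=\Delta_\pm(\alpha+e)+n_\pm-\tfrac1{24}+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $I'\subset(0,h^{-2})$ be a compact interval containing $I$ in its interior, and let $\E_1>\E_0$. Let $J$ be the component of $\{\alpha\in I':\E\le\E_1\}$ containing the given point. On $I'$ we have $as\notin\Z$ for $1\le a\le h$. Hence, for $1\le a\le h-1$, neither $t_a(+\infty)$ nor the limits in Lemma \ref{plateau}(1) vanish.

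By continuity $\epsilon$ is constant on $J$. Since $\mathbf T_{\alpha+1}=-\mathbf T_\alpha$, we may assume $\epsilon=1$, at the cost of shifting $e$ by one. By continuity again, the constant solution near $x=1$ corresponds to $r=s+2l$ with one integer $l\in[0,h-2]$ on all of $J$.

Thus $\Psi([1,1+\delta])$, with the branches of Lemma \ref{cut}, is analytic in $\alpha\in J$. Moving $\Gamma$ to $+\infty$, Lemma \ref{invariant} gives for each $\alpha$
\[
\Psi([1,1+\delta])=\Psi_h(\pi s/h)+2\pi^2(k+js),\qquad j,k\in\Z .
\]
Some pair $(j,k)$ occurs for uncountably many $\alpha$, and hence for all $\alpha\in J$. Lemmas \ref{constant} and \ref{cut} now give, uniformly on $J$,
\[
E_++\frac1{24}=\frac{h-1}{4h}s^2-\frac{h-2}{4(h-1)}(s+2l)^2+\frac{k+js}2+o(1).
\]
Put $e'=(j-2l)(h-1)+2l$. As a polynomial in $s$, the right side is
\[
\frac{(s+he')^2}{4h(h-1)}+n_+=\Delta_+(\alpha+e'+m)+n_+,\qquad n_+\in\tfrac14\Z .
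\]
Set $e=e'+m$. We have $\Delta_-(y)-\Delta_+(y)=my$, so the last claim of Lemma \ref{expand} yields \eqref{parabola} on $J$.

By \eqref{Epm} and Corollary \ref{central},
\[
\E=4\pi\sinh(\tfrac12)\bigl(E_++E_-+\tfrac1{12}\bigr)+o(1).
\]
On $J$ this is a fixed positive multiple of $(\alpha+e)^2$, plus a constant, plus $o(1)$. If $e\ne0$, then $J$ reaches the end of $I'$ in the direction in which this parabola decreases. Since $\E\ge0$, this bounds $|e|$ independently of $\E_1$. Hence $J=I'$ if $\E_1$ was chosen large enough. Finally, the $n_\pm$ are bounded because the $E_\pm$ are.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Let $d_N(m;e,n_+,n_-)$ be the number of branches in the sector $m$ with the given label. For each label it is defined for large $N$. We do not yet know that it is bounded, so we first normalize. Put
\[
Z=\sum_{m,m'}Z_{m,m'},\qquad A_N=\max\{Z(N',N';x): N'\le N,\ -\tfrac12\le x\le\tfrac12\}\ge1 .
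\]

\begin{lemma}\label{tails}
For each $b>0$ we have $\sum_te^{-b\E(t)}\le CA_N$ uniformly in $\alpha$, where the sum runs over all sectors. In the scaling limit, locally uniformly in the interior of $\Sigma$,
\[
|Z_{m,m'}(N,M;x)|\le CA_Ne^{-c(|m|+|m'|)} .
\]
\end{lemma}

\begin{proof}
Let $x\in[-\frac12,\frac12]$. All terms on the right of \eqref{trace} are nonnegative, and $|t_1(x)|\le e^{C/N}$ by \eqref{top}. So $Z(N,M';x)\le e^{CM'/N}Z(N,M;x)$ for $M'\ge M$. With \eqref{rot}, this gives $Z(N,M;x)\le CA_N$ and $A_M\le CA_N$ in the scaling limit. Again by \eqref{rot}, each $\sum_mZ_{m,m'}$ is nonnegative. Jensen's inequality now gives, for any $\alpha$,
\[
\sum_te^{-M\E(t)/N}\le\int_{-1/2}^{1/2}\sum_tt_1(x)^M\,dx\le\int_{-1/2}^{1/2}Z(N,M;x)\,dx\le CA_N .
\]
This is the first claim. Combining it with \eqref{trace}, \eqref{harnack}, \eqref{top} and Proposition \ref{sectors} gives $|Z_{m,m'}|\le CA_Ne^{-c|m|}$. By \eqref{rot} the same bound holds with $m'$ in place of $m$.
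\end{proof}

Put $\sigma_\pm=\rho e^{\pm x}$.

\begin{proposition}\label{structure}
Let $N\to\infty$ along a sequence, and let $A_N'\ge A_N$. Along a subsequence, each $d_N(m;e,n_+,n_-)/A_N'$ tends to a limit $d_m(n_+,n_-)$ which is independent of $e$. It vanishes unless $n_\pm\ge0$, and $d_0(0,0)=\lim1/A_N'$. For all real $\alpha$, in the scaling limit and locally uniformly in real $x$,
\begin{equation}\label{limit}
\frac1{A_N'}\sum_{m'}Z_{m,m'}e^{2\pi i\alpha m'}\longrightarrow F_m\sum_{e\in\Z}e^{-2\pi(\sigma_+\Delta_+(\alpha+e)+\sigma_-\Delta_-(\alpha+e))},
\end{equation}
where
\[
F_m(\sigma_+,\sigma_-)=\sum_{n_+,n_-}d_m(n_+,n_-)\,e^{-2\pi(\sigma_+(n_+-1/24)+\sigma_-(n_--1/24))}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{tails} we may assume that $1/A_N'$ and all the ratios $d_N/A_N'$ converge. By the same lemma, \eqref{harnack} and \eqref{top}, the eigenvalues of energy above $\E_0$ contribute $O(e^{-c\E_0})$ to the left side of \eqref{limit}. So for $\alpha\in I$, Proposition \ref{flow} gives \eqref{limit}, with a coefficient $F_{m,e}\ge0$ inside the sum in place of $F_m$.

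By Lemma \ref{tails} the left side is uniformly bounded in a strip $|\Im\alpha|<c$. By Vitali's theorem it converges for all real $\alpha$ to an analytic function of period $1$. Up to a Gaussian factor in $\alpha$, the right side is a Laurent series in $\exp(-\pi(\sigma_++\sigma_-)\alpha/g)$ with nonnegative coefficients. Its sum continues analytically along the whole positive axis. By Pringsheim's theorem it converges everywhere, so the identity holds for all real $\alpha$. Periodicity and the uniqueness of Laurent coefficients give $F_{m,e}=F_{m,e+1}$ for all $\sigma_\pm>0$. Hence the limits do not depend on $e$.

By Corollary \ref{central} and Lemma \ref{tails}, the limit is $O(e^{2\pi(\sigma_++\sigma_-)/24})$ as $\rho\to\infty$ with $x$ fixed. So every label with $d_m(n_+,n_-)>0$ satisfies
\[
(\Delta_+(y)+n_+)e^x+(\Delta_-(y)+n_-)e^{-x}\ge0\qquad(x,y\in\R).
\]
Taking $y=\pm gm$ and $x\to\pm\infty$ gives $n_\pm\ge0$.

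Finally let $m=\alpha=x=0$. By Proposition \ref{gap} and Lemma \ref{tails}, the limit equals $e^{\pi\rho/6}(\lim1/A_N'+O(e^{-c\rho}))$. This determines $d_0(0,0)$.
\end{proof}

\begin{proposition}\label{bounded}
The sequence $A_N$ is bounded.
\end{proposition}

\begin{proof}
Otherwise $A_N=Z(N,N;x_N)\to\infty$ along a sequence, with $x_N\to x\in[-\frac12,\frac12]$. Let $N'$ be an even integer nearest to $N/2$. Apply Proposition \ref{structure} to the widths $N$ and $N'$, both normalized by $A_N$. Summing over $m$ at $\alpha=0$, we obtain limits
\[
\zeta(\rho)=\lim_{M/N\to\rho}\frac{Z(N,M;x_N)}{A_N},\qquad
\zeta'(\rho)=\lim_{M/N'\to\rho}\frac{Z(N',M;-x_N)}{A_N}.
\]
In both cases $d_0(0,0)=0$. Every remaining term has $m\ne0$ or $n_++n_-\ge1/2$. Since $g\ge2/3$, it satisfies $\Delta_++n_++\Delta_-+n_-\ge1/3$. Also $e^{-|x|}/3>\cosh(x)/12$. So $\zeta$ and $\zeta'$ are sums of strictly decreasing exponentials in $\rho$ with nonnegative coefficients. By \eqref{rot},
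\[
1=\zeta(1)<\zeta(1/2)=\zeta'(2)\le\zeta'(1)\le1,
\]
a contradiction.
\end{proof}

Taking $A_N'$ constant and clearing it, we may now use Proposition \ref{structure} with $A_N'=1$. The $d_m(n_+,n_-)$ are then integers, and $d_0(0,0)=1$. Poisson summation in \eqref{limit} gives, along the subsequence,
\begin{equation}\label{poisson}
Z_{m,m'}\longrightarrow F_m\sqrt{\frac{2g}{\sigma_++\sigma_-}}\,\exp\Bigl(-\frac{2\pi g(m'+i\sigma_+m)(m'-i\sigma_-m)}{\sigma_++\sigma_-}\Bigr).
\end{equation}

\begin{theorem}\label{main1}
The limits \eqref{limit} and \eqref{poisson} exist without passing to a subsequence, and
\[
F_m=\frac1{\eta(i\sigma_+)\eta(i\sigma_-)} .
\]
Parts (1) and (2) of the Main Theorem hold.
\end{theorem}

\begin{proof}
Use \eqref{rot} to write $Z_{m,0}(N+2,M;x)-Z_{m,0}(N,M;x)$ in terms of the eigenvalues of width $M$. This difference tends to $0$ by Lemmas \ref{expand} and \ref{tails}. So by \eqref{poisson}, $d_{N+2}$ and $d_N$ have the same limits along any subsequence on which both converge. Since they are bounded integers, each $d_N(m;e,n_+,n_-)$ is eventually constant. This proves the first claim.

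Put $\Phi_m(i\sigma_+,i\sigma_-)=\eta(i\sigma_+)\eta(i\sigma_-)F_m$. Then $\Phi_m(\tau,\tau')$ is a power series in $e^{\pi i\tau/2}$ and $e^{\pi i\tau'/2}$. It converges for $\tau,\tau'$ in the upper half-plane, and $\Phi_0$ has constant term $1$. By \eqref{rot}, \eqref{poisson} and $\eta(i/\sigma)=\sqrt\sigma\,\eta(i\sigma)$,
\[
\Phi_m(\tau,\tau')=\Phi_0(-1/\tau,-1/\tau').
\]
This holds on the product of the imaginary axes, and hence everywhere.

Let $\mathsf S,\mathsf T$ be the standard generators of $PSL_2(\Z)$. The group $\mathcal G\subset PSL_2(\Z)^2$ preserving $\Phi_0$ contains $(\mathsf S,\mathsf S)$. Since $n_+-n_-\in\Z$ and $4n_+\in\Z$, it also contains $(\mathsf T,\mathsf T^{-1})$ and $(\mathsf T^4,1)$. Its first projection is onto. So $\{\gamma:(\gamma,1)\in\mathcal G\}$ is a normal subgroup containing $\mathsf T^4$. It has finite index, because $\langle\mathsf S,\mathsf T\mid\mathsf S^2,(\mathsf{ST})^3,\mathsf T^4\rangle$ is finite.

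For fixed $\tau'$, the function $\Phi_0(\cdot,\tau')$ is invariant under this subgroup. It is bounded at every cusp, since $\Phi_0(\gamma\tau,\tau')=\Phi_0(\tau,\gamma'^{-1}\tau')$ for $(\gamma,\gamma')\in\mathcal G$. It is therefore constant. The same argument applies to the second variable. So $\Phi_0=1$, and then $\Phi_m=1$ for all $m$.

For (1), consider the counting measures of the pairs $(E_+,E_-)$ of Lemma \ref{expand}. By Lemma \ref{tails} and \eqref{limit}, every subsequential limit has the same Laplace transform as the measure given by the triples $(e,\mu_+,\mu_-)$, so the two are equal. An eigenvalue with $|t_1(0)|\ge e^{-2\pi E/N}$ has bounded energy by \eqref{harnack} and \eqref{top}. This proves (1).

By Lemma \ref{tails} and Vitali's theorem, \eqref{poisson} extends to the interior of $\Sigma$. At $x=iy$ we have $i\sigma_+=\tau$ and $i\sigma_-=-\bar\tau$, which gives (2).
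\end{proof}

\begin{theorem}\label{main2}
Conjecture \ref{conj} holds for every $X$ with Coxeter number $h\ge3$.
\end{theorem}

\begin{proof}
We recall the exact loop expansion of \cite{BKW,Pas2,DSZ}. Choose one of the two terms of the RSOS weight at each vertex. This splits the vertices, and the edges form disjoint loops which separate regions of constant label. The factors $\psi$ give each region the weight $\psi_j$ raised to its Euler characteristic. Sum over the labels, starting from the innermost regions. Each contractible loop contributes $2\cos(\pi/h)$. If there are $k\ge0$ noncontractible loops, the remaining sum is
\[
\operatorname{tr}\mathcal I(X)^k=\sum_\nu\bigl(2\cos(\pi\nu/h)\bigr)^k,
\]
where $\nu$ runs over the exponents of $X$.

Now orient the loops, with the weight $e^{\pm\pi i/(4h)}$ for each left or right turn. This reproduces the weight of the contractible loops. Forgetting the splitting gives the six-vertex model, because $\wa^2+\wb^2+2\wa\wb\cos(\pi/h)=\wc^2$ and the two kinds of $\wc$-vertices are equally many. The noncontractible loops are parallel and have total turning zero. Their signed number is $\pm2\gcd(m,m')$, where $\gcd(0,0)=0$. Summing $\cos(2\vartheta\gcd(m,m'))$ over their orientations gives $(2\cos\vartheta)^k$. Therefore
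\[
Z_X=\sum_{m,m'}\sum_\nu\cos\frac{2\pi\nu\gcd(m,m')}h\,Z_{m,m'} .
\]
By Theorem \ref{main1} and Lemma \ref{tails}, we may pass to the limit term by term. It remains to use the known identity of modular functions \cite{DSZ,Pas2}
\[
\sum_{m,m'}\sum_\nu\cos\frac{2\pi\nu\gcd(m,m')}h\,\mathcal Z_{m,m'}(\tau)=\sum_{i,j,k}\mathcal N^X_{jk}\,\chi_{i,j}(\tau)\overline{\chi_{i,k}(\tau)} .\qedhere
\]
\end{proof}

For $h=3$ we have $\beta=\wa+\wb$. Split each vertex independently, with probabilities $\wa/\beta$ and $\wb/\beta$. The resulting loops are the interfaces of critical bond percolation on the square lattice formed by the even faces, and $y=0$ is the isotropic case. We obtain the formula predicted by Pinson \cite{Pin}.

\begin{corollary}
Let $p,p'$ be coprime integers. The probability that some percolation interface has homology class $\pm(p,p')$, with $p$ the horizontal winding, converges in the scaling limit to
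\[
\sum_{j\in\Z}\Bigl(\cos\frac{2\pi j}3-(-1)^j\Bigr)\mathcal Z_{jp',jp}(\tau),\qquad g=\frac23 .
\]
\end{corollary}

\begin{proof}
Consider the same sum with $Z_{jp',jp}$ in place of $\mathcal Z_{jp',jp}$. By the loop expansion, it weights a configuration with $k\ge0$ loops of class $\pm(p,p')$ by $(2\cos\frac\pi3)^k-(2\cos\frac\pi2)^k$. This is $1$ if $k>0$ and $0$ if $k=0$. Now apply Theorem \ref{main1} and Lemma \ref{tails}.
\end{proof}

\begin{remark}
The proof uses the closure of \eqref{Tsys} after finitely many steps. It therefore covers only the anisotropies $-\cos(\pi/h)$ with $h$ an integer. We do not treat the RSOS models of higher rank, or correlation functions.
\end{remark}

\begin{example}
Let $X=D_4$, so that $h=6$. One sublattice of faces carries the central node, and the other carries the spins of the critical three-state Potts model. A translation exchanges the two choices of sublattice, so each contributes $Z_X/2$. The normalized Potts partition function therefore converges to
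\[
\sum_{i=1}^2\bigl(|\chi_{i,1}+\chi_{i,5}|^2+2|\chi_{i,3}|^2\bigr),
\]
the modular invariant of central charge $4/5$.
\end{example}

\end{document}
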